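# The sharp decay exponent for linear and nonlinear Favard lengths of the four-corner Cantor set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bongers and Taylor proved that, for a transversal family of projections, the $n$-th generation of the four-corner Cantor set has average projected length at least $c/n$. For smooth families we prove the upper bound $C(\log n)^5/n$, so the decay exponent is exactly $1$. The best previous upper bound, even for orthogonal projections, was $n^{-1/5+o(1)}$. We also strengthen the Bongers–Taylor inequality, which raises the lower bound to $c\log n/n$ for circles and many other families. Finally, we prove a power law for every strongly separated, noncollinear planar self-similar $1$-set generated by homotheties of equal ratio.

## 1. Introduction

Write $F(r)$ for the $r$-neighbourhood of $F$, and $P_\theta x=x\cdot(\cos\theta,\sin\theta)$. Let $\Omega\subset\mathbb R^2$ be bounded, open and convex, let $A$ be a compact interval, and let $(\alpha,x)\mapsto\Phi_\alpha(x)\in\mathbb R$ be continuous on $A\times\Omega$. Put
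$$\operatorname{Fav}_\Phi(F)=\int_A|\Phi_\alpha(F)|\,d\alpha .$$
The family $\{P_\theta\}$ gives the classical Favard length $\operatorname{Fav}$. The family $\Phi$ is *transversal* if
$$|\{\alpha:|\Phi_\alpha(x)-\Phi_\alpha(x')|\le r\}|\lesssim r/|x-x'|.\tag{1.1}$$

The main theorem of Bongers and Taylor [BT, Theorem 1.5] extends a theorem of Mattila [Mat]. In the critical planar case it says that, if $\Phi$ is transversal and the compact set $F\subset\Omega$ carries a probability measure with $\mu(B(x,\rho))\lesssim\rho$, then
$$\operatorname{Fav}_\Phi(F(r))\gtrsim 1/\log(1/r).\tag{1.2}$$

Call a transversal family *regular* if
$$\nabla\Phi_\alpha(x)=\lambda(\alpha,x)\,(\cos\theta(\alpha,x),\sin\theta(\alpha,x)),$$
where $\lambda\asymp1$, both $\lambda$ and $\theta$ are Lipschitz in $x$ uniformly in $\alpha$, and $|\theta(\alpha,x)-\theta(\alpha',x)|\asymp|\alpha-\alpha'|$. Orthogonal projections are regular. After localisation, so are the planar curve projections and radial projections of [BT].

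Let $D\subset\mathbb R^2$ consist of $L\ge3$ points, not all collinear, and let $S=\{\sum_{k\ge1}L^{-k}d_k:d_k\in D\}$. Call $S$ *admissible* if the sets $d+S$, $d\in D$, are disjoint. The four-corner set $\mathcal K$, with generations $\mathcal K_n$, is the case $D=\{0,3\}^2$. It is the principal application of (1.2) in [BT].

### Previously known results

* **Upper bounds for $\mathcal K$.** Nazarov, Peres and Volberg [NPV] proved $\operatorname{Fav}(\mathcal K_n)\le n^{-1/6+o(1)}$. Marshall [Mar] improved this to $n^{-1/5+o(1)}$.
* **Admissible sets.** The best general bound is $C\exp(-c\sqrt{\log n})$, due to Bond and Volberg [BoV2]. Power laws were known under additional hypotheses; see [BLV, Mar].
* **Nonlinear families.** Cladek, Davey and Taylor [CDT] and Łaba, McDonald and Taylor [LMT] showed that such upper bounds transfer to nonlinear families. Their lower bound is $c/n$, as in (1.2).
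* **Better lower bounds for $\mathcal K$.** The bound $c\log n/n$ was known for lines [BaV] and for circles whose radius grows with $n$ [BoV1].
* **Other sets.** The rate in (1.2) is attained by random sets [CSS, LMT]. For each $a<1$, a self-similar set with rotations and decay $O(n^{-a})$ is constructed in [JMMR].

### New results

**Theorem A.** *Let $\Phi$ be regular and let $S\subset\Omega$ be a homothetic copy of $\mathcal K$. For large $n$,*
$$\frac1n\lesssim\operatorname{Fav}_\Phi(S(4^{-n}))\lesssim\frac{(\log n)^5}{n}.$$
*If $\nabla\Phi_\alpha(x)$ is parallel to $(2,\pm1)$ or $(1,\pm2)$ for some $x\in S$ and some interior point $\alpha$ of $A$, then the lower bound improves to $\log n/n$.*

The bound $1/n$ is (1.2). The upper bound is new for every family, and the improved lower bound is new for nonlinear families. In particular,
$$\frac{\log n}{n}\lesssim\operatorname{Fav}(\mathcal K_n)\lesssim\frac{(\log n)^5}{n}.$$
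The same bounds hold for the Favard curve length $|\mathcal K_n+\Gamma|$ of a fixed circle $\Gamma$, by cutting $\Gamma$ and $\mathcal K$ into finitely many small pieces.

The analytic capacity satisfies $\gamma(\mathcal K_n)\asymp n^{-1/2}$ [MTV], so $\operatorname{Fav}(\mathcal K_n)=\gamma(\mathcal K_n)^{2+o(1)}$. This answers the question, stated as open in [BT], of which quantity is larger. We do not determine the exact power of $\log n$.

**Theorem B.** *For every admissible $S$ there is $c>0$ such that $\operatorname{Fav}_\Phi(S(L^{-n}))\lesssim n^{-c}$ for every regular $\Phi$ with $S\subset\Omega$ and all large $n$. Moreover, for almost every $\theta$,*
$$\frac1n\lesssim_\theta|P_\theta(S(L^{-n}))|\lesssim_\theta\frac{\log n}{n}\qquad(n\ge2).$$

The improved lower bound comes from a refinement of (1.2). For an interval $I$ of angles, let $J_r(I)$ be the integral of $|x-x'|^{-1}d\mu(x)\,d\mu(x')$ over the pairs with $|x-x'|\ge r$ and $P_\theta(x-x')=0$ for some $\theta\in I$.

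**Theorem C.** *Let $\Phi$ be regular and let $F,\mu$ be as in (1.2). Let $\Theta$ be an interval of length at most $1$ contained in $\theta(A,x)$ for every $x\in F$. For small $r$ and every finite family $\mathcal I$ of disjoint subintervals of $\Theta$,*
$$\operatorname{Fav}_\Phi(F(r))\gtrsim\sum_{I\in\mathcal I}\frac{|I|^2}{J_r(3I)+\log(2/|I|)}.$$

Such a $\Theta$ always exists after restricting $\mu$ to a small ball. Taking $\mathcal I=\{\Theta\}$ recovers (1.2) for regular families.

### Method

Let $E_n(t)$ be the squared $L^2$ norm, at scale $L^{-n}$, of the projection with slope parameter $t$ of the natural measure on $S$. We show that correlations between different pieces of $S$ stabilise exponentially fast (§3). As a result, the projected length at depth $N$ is controlled by the single ratio $E_{4m}/E_m$ with $m\asymp\log N$ (§4). If this ratio is close to $1$, the projected pieces almost tile, and we show that this is rare (§§5–6). The link between projections and exact tilings goes back to Kenyon [Ke].

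## 2. Preliminaries

Fix an admissible $S$. Constants may depend on $D$. An invertible affine map changes projected lengths of neighbourhoods by bounded factors and acts diffeomorphically on directions. So in §§2–6 we assume $(0,0),(1,0),(0,1)\in D$, and for the four-corner set we take $D=\{0,1\}^2$. Since we may exchange coordinates, it suffices to treat
$$\pi_t x=x_1+tx_2,\qquad |t|\le1.$$

Let $\mu$ be the law of $\sum L^{-k}d_k$ with independent uniform digits, and let $\mu_t=\pi_{t\#}\mu$. For $w\in D^j$ put $V_w=\sum_{k\le j}L^{j-k}w_k$ and $S_w=L^{-j}(V_w+S)$. By admissibility, $\mu(B(x,r))\lesssim r$, and the points $V_w$, $w\in D^j$, are $c$-separated.

Fix an interval $T=[-b,b]$ containing $\pi_tS+[-1,1]$ and $L^{-1}(\pi_td+T)$ for all $t$ and $d$. Put
$$T_w=L^{-j}(\pi_tV_w+T),\qquad p_n(t)=\Big|\bigcup_{w\in D^n}T_w\Big|\asymp|\pi_t(S(L^{-n}))|.$$
These intervals are nested, so $p_n$ is nonincreasing.

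### A monotone kernel

Let $\varphi(x)=\frac32(1-|x|)_+^2$ and $\varphi_n(x)=L^n\varphi(L^nx)$. Then
$$\hat\varphi(s)=6(\omega-\sin\omega)/\omega^3>0,\qquad\omega=2\pi s.$$
Integrating $1-\cos L\omega\le L^2(1-\cos\omega)$ shows that $\hat\varphi(Ls)/\hat\varphi(s)<1$ for $s\ne0$. This ratio is $1-(L^2-1)\omega^2/20+O(\omega^4)$ near $0$ and tends to $L^{-2}$ at infinity. Hence it is at most $1-c\min(1,s^2)$. For every finite signed measure $\nu$ and all $m<n$, it follows that
$$\int\min(1,|L^{-m}s|^2)\,|\widehat{\nu*\varphi_n}(s)|^2ds\lesssim\|\nu*\varphi_n\|_2^2-\|\nu*\varphi_m\|_2^2.\tag{2.1}$$

Suppressing $t$, define
$$f_n=\mu_t*\varphi_n,\quad E_n=\|f_n\|_2^2,\quad h_n(x)=\int f_n(y)f_n(y+x)\,dy,\quad \varepsilon_m=\frac{E_{4m}}{E_m}-1.$$
Then $E_n$ is nondecreasing, $0\le h_n\le E_n$, and $h_n$ is supported in $[-2b,2b]$. Cauchy–Schwarz gives $p_nE_n\ge1$, so $E_n\gtrsim1$. Self-similarity gives
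$$f_{j+n}(y)=\sum_{w\in D^j}f_n(L^jy-\pi_tV_w),\tag{2.2}$$
$$h_{j+n}(x)=L^{-j}\sum_{w,w'\in D^j}h_n\big(L^jx+\pi_t(V_w-V_{w'})\big).\tag{2.3}$$
The summand in (2.2) is nonnegative and supported in $T_w$. The squared $L^2$ norms of these summands add up to $E_n$.

### Fourier estimates

Put
$$M(\xi)=L^{-1}\sum_{d\in D}e^{-2\pi id\cdot\xi},\qquad \Pi_j(\zeta)=\prod_{i=0}^{j-1}|M(L^i\zeta)|^2,$$
$$\Psi(\xi)=|\hat\mu(\xi)|^2=\prod_{k\ge1}|M(L^{-k}\xi)|^2.$$
Below, $B$ denotes a unit lattice square and $q$ an $L$-adic square of side $L^{-j}$.

**Lemma 1.** *There are $p\ge2$ and $\eta\in(0,1)$ such that, for all $R\ge1$, $j\geq 0$ and $B$:*

*(a) $\sum_{B\subset[-R,R]^2}\sup_B\Psi\lesssim R$, and $\int_B\Pi_j\lesssim L^{-j}$.*

*(b) $\sum_{q\subset B}\sup_q\Pi_j^p\lesssim L^{j/2}$.*

*(c) $\int_{|\xi|\le R}(\Psi^2+|\nabla\Psi|^2)\lesssim R^{1-\eta}$.*

*Proof.* (a) The convolution of $\mu$ with a Gaussian of width $1/R$ has integral $1$ and supremum $O(R)$. By Plancherel, $\int_{|\xi|\le R}\Psi\lesssim R$. Since $\mu$ has compact support, $\Psi\lesssim\Psi*(1+|\cdot|)^{-10}$, and the first bound follows. For the second, $\Pi_j$ is the squared modulus of the Fourier transform of $L^{-j}\sum_w\delta_{V_w}$. Convolve this measure with a modulated Gaussian of unit width, and use Plancherel and the separation of the $V_w$.

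(b) This is an argument of Erdős–Kahane type. We have
$$|M(\zeta)|\le G(\zeta):=L^{-1}\big(|1+e^{2\pi i\zeta_1}+e^{2\pi i\zeta_2}|+L-3\big).$$
The function $G$ is defined on $\mathbb R^2/\mathbb Z^2$ and satisfies $G\le1$, with equality only at $0$. Put $\Sigma_j=\sum_{q\subset B}\prod_{i<j}\sup_{L^iq}G^{2p}$.

For $j\ge2$, a square of side $L^{1-j}$ in the torus has $L^2$ preimages under multiplication by $L$, at mutual distances at least $2/(3L)$. So $G\le1-c$ on all but at most one of them. For large $p$ this gives
$$\Sigma_j\le(1+L^2(1-c)^{2p})\Sigma_{j-1}\le L^{1/2}\Sigma_{j-1}.$$

(c) Since $\Psi(L^j\zeta)\le\Pi_j(\zeta)$, part (b) gives $\int_{|\xi|\le R}\Psi^p\lesssim R^{1/2}$. Hölder's inequality and (a) give the bound for $\Psi^2$. Finally, $\Psi$ is the transform of a positive compactly supported measure $\sigma$, and $\partial_k\Psi$ is the transform of a measure dominated by $C\sigma$. Convolving with a Gaussian gives
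$$\int|\nabla\Psi|^2e^{-|\xi|^2/R^2}d\xi\lesssim\int\Psi^2e^{-|\xi|^2/R^2}d\xi\lesssim R^{1-\eta}.\qquad\square$$

For $u\ge0$, a change of variables gives
$$\int_{-1}^1\int_{L^{i-1}<|s|\le L^i}u(s,ts)\,ds\,dt\lesssim L^{-i}\int_{|\xi|\le2L^i}u(\xi)\,d\xi.\tag{2.4}$$
With Lemma 1(a), this yields
$$\int_{-1}^1E_n\,dt\lesssim n\qquad(n\ge1).\tag{2.5}$$

## 3. Correlations stabilise exponentially fast

Put $\Delta_n=h_{n+1}-h_n$ and
$$\Gamma_{j,n}(t)=L^{-j}\sum_{\substack{w,w'\in D^j\\ w_1\ne w_1'}}\big|\Delta_n(\pi_t(V_w-V_{w'}))\big|.$$

**Proposition 2.** *There is $\rho<1$ such that $\int_{-1}^1\Gamma_{j,n}^{1/2}\,dt\lesssim\rho^n$ for all $j\ge1$ and all large $n$.*

*Proof.* The functions $\Delta_n$ also satisfy (2.3), so $\Gamma_{j,n}\le\Gamma_{j+\lceil n/2\rceil,\lfloor n/2\rfloor}$. We may therefore assume $j\ge n$.

We have $\hat\Delta_n(s)=\Psi(s,ts)\chi(L^{-n}s)$, where $\chi(s)=\hat\varphi(s/L)^2-\hat\varphi(s)^2$ satisfies $|\chi(s)|\lesssim\min(s^2,s^{-4})$. Differentiation in $t$ replaces $\Psi$ by $s\,\partial_2\Psi$. By (2.4) and Lemma 1(c),
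$$\int_{-1}^1\big(\|\Delta_n\|_2^2+L^{-2n}\|\partial_t\Delta_n\|_2^2\big)dt\lesssim\sum_{i\ge0}L^{-\eta i}L^{-4|i-n|}\lesssim L^{-\eta n}.$$

Partition $[-1,1]$ into intervals $I$ of length $L^{-n}$, and put $g_I(x)=\sup_{t\in I}|\Delta_n(x)|$. The one-dimensional Sobolev inequality gives
$$|I|\,g_I(x)^2\lesssim\int_I\big(|\Delta_n(x)|^2+|I|^2|\partial_t\Delta_n(x)|^2\big)dt.$$
Since $g_I$ is supported in $[-2b,2b]$, Cauchy–Schwarz yields
$$\sum_I|I|\,\|g_I\|_1\lesssim L^{-\eta n/2}.\tag{3.1}$$

Fix $I$. Call a pair $(w,w')$ with $w_1\ne w_1'$ *relevant* if $V=V_w-V_{w'}$ satisfies $|\pi_tV|\le2b$ for some $t\in I$. Only these pairs contribute to $\Gamma_{j,n}$ on $I$. Since $j$ is large, admissibility gives $|V|\asymp L^j$. For a relevant pair, the second coordinate of $V$ therefore has modulus $\asymp L^j$. Hence
$$\int_I|\Delta_n(\pi_tV)|\,dt\le\int_Ig_I(\pi_tV)\,dt\lesssim L^{-j}\|g_I\|_1.$$

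If $(w,w')$ is relevant, then $|\pi_t(x-x')|\le CL^{-n}$ for all $(x,x')\in S_w\times S_{w'}$ and *all* $t\in I$. So for every $t\in I$,
$$L^{-2j}\#\{\text{relevant pairs}\}\lesssim\sum_Q\mu_t(Q)^2\lesssim L^{-n}E_n(t),$$
where $Q$ runs over a grid of intervals of length $L^{-n}/2$.

The last two displays give $\int_I\Gamma_{j,n}\lesssim|I|\,\|g_I\|_1\inf_IE_n$. By (3.1), $\int\Gamma_{j,n}/E_n\lesssim L^{-\eta n/2}$. Cauchy–Schwarz and (2.5) now give $\int\Gamma_{j,n}^{1/2}\lesssim n^{1/2}L^{-\eta n/4}$. $\square$

## 4. From energy growth to short projections

Given a large $N$, put $m=\lceil C_0\log N\rceil$, where $C_0$ is fixed so that $\rho^m\le N^{-5}$ and $L^{-m}\le N^{-1}$.

**Proposition 3.** *For all $t\in[-1,1]$ outside a set of measure $O(N^{-2})$,*
$$p_N(t)\lesssim\frac mN\Big(1+\frac1{\varepsilon_m(t)}\Big).$$

*Proof.* Let $\mathcal E=\sum_{j\le N}\sum_{n\ge m}\Gamma_{j,n}$. Proposition 2 gives $\int\mathcal E^{1/2}\lesssim N^{-4}$. So $\mathcal E\le N^{-4}$ outside a set of measure $O(N^{-2})$. Fix such a $t$. We may assume $\varepsilon_m\ge m/N$, as otherwise the claim is trivial.

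**Step 1: linear growth.** By (2.3),
$$E_{n+1}-E_n=L^{-1}\sum_{d\ne d'}h_n(\pi_t(d-d')),\qquad\text{so}\qquad|E_{n+2}-2E_{n+1}+E_n|\le\Gamma_{1,n}.\tag{4.1}$$
Thus the increments with $n\ge m$ differ from one another by at most $N^{-4}$. Their mean over $m\le n<4m$ is $\varepsilon_mE_m/(3m)\gtrsim1/N$. Consequently
$$E_\ell/E_m\gtrsim\varepsilon_m\ell/m\qquad(\ell\ge2m).\tag{4.2}$$

**Step 2: a stopping time.** We claim that for each $\ell\le N$ there is $\beta\in[c,1]$ such that
$$p_{n+\ell}\le C\beta E_m/E_\ell+(1-\beta)p_n\qquad(n\ge0).\tag{4.3}$$
Stopping at high multiplicity and iterating are ideas of [NPV], refined in [Mar]. The new point is that the off-diagonal terms cost only $E_m$.

Let $H=c_1E_\ell/E_m$, with $c_1\le1$ so small that $\frac32H\le E_\ell/4$. If $H<1$, then (4.3) holds with $\beta=1$. So assume $H\ge1$.

For an $L$-adic interval $Q$ of length $L^{-j}$, $0\le j\le\ell$, let
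$$W(Q)=\{w\in D^j:T_w\cap Q\ne\emptyset\}.$$
Let $\mathcal Q$ be the family of maximal such intervals with $\#W(Q)>H$, and let $U$ be its union. Maximality gives $\#W(Q)\le LH$ for $Q\in\mathcal Q$. Off $U$ we have $f_\ell\le\frac32H$ by (2.2), so $\int_{U^c}f_\ell^2\le E_\ell/4$.

For every $i$ we have $h_i\le E_m+\sum_{n\ge m}|\Delta_n|$. Use this for the off-diagonal terms below, and $h_{\ell-j}(0)\le E_\ell$ for the diagonal ones. For $Q\in\mathcal Q$ of length $L^{-j}$,
$$\begin{aligned}\int_Qf_\ell^2&\le L^{-j}\sum_{w,w'\in W(Q)}h_{\ell-j}(\pi_t(V_w-V_{w'}))\\
&\le|Q|(LHE_\ell+L^2H^2E_m)+L^{-j}\sum_{\substack{w,w'\in W(Q)\\ w\ne w'}}\ \sum_{n\ge m}|\Delta_n(\pi_t(V_w-V_{w'}))|.\end{aligned}$$
Each word belongs to $O(1)$ sets $W(Q)$. Also, cancelling common prefixes gives
$$L^{-j}\sum_{w\ne w'\in D^j}|\Delta_n(\pi_t(V_w-V_{w'}))|=\sum_{i=1}^j\Gamma_{i,n}.$$
So the terms involving $\Delta_n$ add up, over all $Q$, to $O(N\mathcal E)$. Since $HE_m\le E_\ell$, we obtain
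$$E_\ell\le E_\ell/4+CH|U|E_\ell+O(N^{-3}).$$
Hence $H|U|\gtrsim1$.

Let $Q^*$ be the closed concentric $(4b+1)$-fold dilate of $Q$. It contains $T_w$ for every $w\in W(Q)$. By Vitali's lemma there is $\mathcal Q'\subset\mathcal Q$ with disjoint dilates and $\sum_{\mathcal Q'}|Q|\gtrsim|U|$. Mark the words of $D^\ell$ that have a prefix in some $W(Q)$, $Q\in\mathcal Q'$. By disjointness, the proportion of marked words is
$$\beta=\sum_{\mathcal Q'}|Q|\,\#W(Q)\ge H\sum_{\mathcal Q'}|Q|\gtrsim1.$$
The intervals of the marked words lie in $\bigcup_{\mathcal Q'}Q^*$, which has length $O(\beta/H)$. Each unmarked word contributes at most $L^{-\ell}p_n$ to $p_{n+\ell}$. This proves (4.3).

**Step 3: iteration.** Fix an integer $r$ with $(1-c)^r\le1/4$. Applying (4.3) $r$ times and using (4.2), we get
$$p_{2r\ell}\le\frac{Cm}{\varepsilon_m\ell}+\frac14p_{r\ell}\qquad(2m\le\ell\le N).$$
So $a_\ell=\ell p_{r\ell}$ satisfies $a_{2\ell}\le2Cm/\varepsilon_m+a_\ell/2$, and $a_{2m}\lesssim m$. Hence $a_\ell\lesssim m+m/\varepsilon_m$ for all $\ell=2^im\le N$ with $i\ge1$. Take the largest such $\ell$ with $r\ell\le N$, and use $p_N\le p_{r\ell}$. $\square$

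## 5. The energy rarely stalls: admissible sets

**Proposition 4.** *There is $\kappa>0$ such that, for large $m$ and $\varepsilon\ge L^{-m}$,*
$$|\{t\in[-1,1]:\varepsilon_m(t)\le\varepsilon\}|\lesssim m\varepsilon^\kappa.$$

*Proof.* We may assume that $\varepsilon$ is small. Delete the digit in position $2m+1$, by setting
$$F(y)=\sum_{w\in D^{2m}}f_{2m-1}(L^{2m+1}y-L\pi_tV_w).$$
Then $f_{4m}(y)=\sum_dF(y-L^{-2m-1}\pi_td)$. With $\zeta=L^{-2m}(s,ts)$ we have
$$|L\hat F(s)|^2=\Pi_{2m}(\zeta)\Psi(\zeta/L)\hat\varphi(L^{-2m}\zeta_1)^2,\qquad|\hat f_{4m}(s)|^2=|M(\zeta/L)|^2|L\hat F(s)|^2.$$
Keeping only the diagonal terms of $\|F\|_2^2$ gives $\int|L\hat F|^2\ge LE_{2m-1}\ge3E_m$.

Suppose $\varepsilon_m(t)\le\varepsilon$. Fix $c_2>0$ such that $|M(\zeta/L)|^2\ge3/4$ whenever $|\zeta_2|\le|\zeta_1|\le c_2$. Put $Z=\{\zeta:|M(\zeta/L)|^2\le C_1\varepsilon\}$. We bound two parts of $\int|L\hat F|^2$.

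* The region $|\zeta_1|\le c_2$ contributes at most $\frac43E_{4m}\le2E_m$.
* By (2.1), $\int_{|s|\ge L^m}|\hat f_{4m}|^2\lesssim\varepsilon E_m$. So, if $C_1$ is large, the region where $|\zeta_1|>c_2$ and $\zeta\notin Z$ contributes at most $E_m/2$.

The remaining region contributes at least $E_m/2\gtrsim1$. Integrate this over $t$, using $ds\,dt=L^{2m}d\zeta/|\zeta_1|$. Apply Lemma 1(a) on each range $|\zeta_1|\asymp L^i$; the ranges with $i>2m$ are summable because of $\hat\varphi$. We get
$$|\{\varepsilon_m\le\varepsilon\}|\lesssim m\,\sup_B\int_{B\cap Z}L^{2m}\Pi_{2m}.\tag{5.1}$$

Let $j=\lfloor\log_L(1/\varepsilon)/(2L)\rfloor\le m$. We claim that $Z$ meets $O(j^2L^j)$ of the squares $q\subset B$ of side $L^{-j}$.

Choose a unit vector $v$ for which the numbers $d\cdot v$, $d\in D$, are distinct. Invertibility of the Vandermonde matrix gives $\max_{0\le i<L}|\partial_v^iM|\gtrsim1$ everywhere. By Taylor's formula along $v$, every $q$ contains a point where
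$$|M(\zeta/L)|^2\ge cL^{-2j(L-1)}>3C_1\varepsilon.$$
On $B$, a Taylor polynomial $P$ of degree $O(j)$ approximates $|M(\cdot/L)|^2$ to within $C_1\varepsilon/2$. So every $q$ that meets $Z$ also meets the algebraic curve $\{P=2C_1\varepsilon\}$. This curve has $O(j^2)$ connected components, by Harnack's bound. It contains $O(j)$ grid lines, and it meets every other grid line in $O(j)$ points. The claim follows.

Since $\Pi_{2m}(\zeta)=\Pi_j(\zeta)\Pi_{2m-j}(L^j\zeta)$, Lemma 1(a) gives $\int_qL^{2m}\Pi_{2m}\lesssim L^{-j}\sup_q\Pi_j$. By Hölder's inequality and Lemma 1(b),
$$\int_{B\cap Z}L^{2m}\Pi_{2m}\lesssim L^{-j}(j^2L^j)^{1-1/p}L^{j/(2p)}\le j^2L^{-j/(2p)}\lesssim\varepsilon^\kappa.$$
Inserting this in (5.1) completes the proof. $\square$

## 6. The energy rarely stalls: the four-corner set

**Proposition 5.** *Let $D=\{0,1\}^2$. For large $m$ and $\varepsilon\ge4^{-m}$,*
$$|\{t\in[1/4,1]:\varepsilon_m(t)\le\varepsilon\}|\lesssim m^3\varepsilon.$$

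*Proof.* Let $\Lambda=4^r$ be the largest power of $4$ not exceeding $c_3/(m\varepsilon)$, where $c_3$ is a small constant. We may assume $r\ge1$, as otherwise the claim is trivial. Then $\varepsilon$ is small and $r<m$.

Write points of $S$ as $\sum4^{-i}(a_i,b_i)$. For $2m\le k\le3m$ put
$$f=f_{4m},\qquad g=\pi_{t\#}((-1)^{a_{2m}}\mu)*\varphi_{4m},\qquad g_k=\pi_{t\#}((-1)^{b_k}\mu)*\varphi_{4m},$$
$$u=4^{-2m},\qquad v_k=t4^{-k},\qquad G_k(y)=\Lambda^{-2}\sum_{0\le i,j<\Lambda}(-1)^jg_k(y+iu+jv_k).$$
We will show that $\varepsilon_m(t)\le\varepsilon$ forces $\sum_k\|G_k\|_2^2\gtrsim1$, while this sum is small on average over $t$.

In Steps 1 and 2, assume $\varepsilon_m(t)\le\varepsilon$ and write $E=E_m$. By (2.1),
$$\|f(\cdot+z)-f\|_2^2\lesssim\varepsilon E\qquad(|z|\le4^{-m}).\tag{6.1}$$

**Step 1: $g$ oscillates.** Let $\nu=\pi_{t\#}((-1)^{a_{2m}}\mu)$ and $n\in\{3m,4m\}$. The function $\nu*\varphi_n$ is the sum (2.2) for $f_n$, with $j=2m$ and with signs inserted. Hence
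$$(1-\varepsilon)E\le2E_{n-2m}-E_n\le\|\nu*\varphi_n\|_2^2\le E_n\le(1+\varepsilon)E.$$
By (2.1), it follows that $\int_{|s|\ge4^{3m-1}}|\hat g|^2\lesssim\varepsilon E$.

Next, $g(y)+g(y-u)=f(y)-f(y-u)$. So (6.1) gives $\int\cos^2(\pi us)|\hat g(s)|^2ds\lesssim\varepsilon E$, and therefore $\int_{|s|\le4^{2m-1}}|\hat g|^2\lesssim\varepsilon E$.

The remaining frequencies carry mass at least $E/2$. For each such frequency $s$, some $k\in[2m,3m]$ satisfies $1/64\le v_k|s|\le1/4$. By Plancherel,
$$E\lesssim\sum_{k=2m}^{3m}\|g(\cdot+v_k)-g\|_2^2.\tag{6.2}$$

**Step 2: a tiling argument.** Fix $k$ and write $v=v_k$. We claim that
$$\|g(\cdot+v)-g\|_2^2\lesssim\|G_k\|_2^2+\Lambda\varepsilon E.\tag{6.3}$$
This is a quantitative form of the familiar fact that a tiling of the plane by translates of a square consists of rows or of columns.

Let $F=\pi_{t\#}(\mathbf 1_{\{a_{2m}=b_k=0\}}\mu)*\varphi_{4m}$, and put $F_{ab}(y)=F(y-au-bv)$ for $a,b\in\{0,1\}$. Then
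$$f=\sum F_{ab},\qquad g=\sum(-1)^aF_{ab},\qquad g_k=\sum(-1)^bF_{ab}.$$
Put $X=f^2-\sum F_{ab}^2\ge0$. Each $F_{ab}$ is a sum of level-$k$ pieces from (2.2), so
$$\int X\le E_{4m}-E_{4m-k}\le\varepsilon E.\tag{6.4}$$
Also $(f-|g|)^2\le f^2-g^2\le2X$. Let $Y=\{y:g(y)g(y+v)<0\}$. Off $Y$, we have $|g(y+v)-g(y)|=\big||g(y+v)|-|g(y)|\big|$. On $Y$, this difference is at most $f(y)+f(y+v)$. So (6.1) and (6.4) give
$$\|g(\cdot+v)-g\|_2^2\lesssim\int_Yf^2+\varepsilon E.\tag{6.5}$$

Fix $y\in Y$, so that $f(y)>0$. For $z=(i,j)\in\mathbb Z^2$ write $y_z=y+iu+jv$. Place a *tile* $\tau+\{0,1\}^2$ at each $\tau\in\mathbb Z^2$ with $F(y_\tau)>f(y)/2$. Call the site $z$ *good* if
$$|f(y_z)-f(y)|^2+X(y_z)\le10^{-4}f(y)^2.$$
We have $X\ge f\,(f-\max F_{ab})$. So at a good site, one of the four values $F_{ab}(y_z)$ is at least $0.98f(y)$, and the other three add up to at most $0.01f(y)$. Thus a good site is covered by exactly one tile $\tau$, and
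$$(-1)^{i-\tau_1}g(y_z)\ge f(y)/2,\qquad(-1)^{j-\tau_2}g_k(y_z)\ge f(y)/2.\tag{6.6}$$
The tiles covering two horizontally adjacent good sites either coincide or have first coordinates differing by $2$. So the parity of $\tau_1$ is constant along a horizontal run of good sites. Likewise, the parity of $\tau_2$ is constant along a vertical run.

Fix $0\le i,j<\Lambda$. Suppose that the following $O(\Lambda)$ sites are all good:
$$(i',0),\ (i',1)\quad(0\le i'\le i),\qquad\qquad(i,j')\quad(0\le j'\le j).$$
Since $y\in Y$, the tiles covering $(0,0)$ and $(0,1)$ have first coordinates of opposite parity. The same then holds at $(i,0)$ and $(i,1)$. So the tile covering $(i,0)$ does not cover $(i,1)$, and it has $\tau_2=-1$. The tile covering $(i,j)$ therefore has $\tau_2$ odd, and (6.6) gives
$$(-1)^{j+1}g_k(y_{(i,j)})\ge f(y)/2.\tag{6.7}$$

Let $Y_{ij}$ be the set of $y\in Y$ for which one of the listed sites is not good. All shifts involved are at most $2\Lambda u\le4^{-m}$. By (6.1), (6.4) and a union bound,
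$$\int_{Y_{ij}}\big(f(y)^2+f(y_{(i,j)})^2\big)dy\lesssim\Lambda\varepsilon E.$$
Multiply (6.7) by $f(y)$ and integrate over $Y\setminus Y_{ij}$. On $Y_{ij}$ use $|g_k|\le f$. Averaging over $i$ and $j$, we obtain
$$\frac12\int_Yf^2\le-\int_YfG_k+C\Lambda\varepsilon E\le\frac14\int_Yf^2+\|G_k\|_2^2+C\Lambda\varepsilon E.$$
With (6.5), this proves (6.3).

Since $m\Lambda\varepsilon\le c_3$, (6.2) and (6.3) show, for small $c_3$, that
$$\varepsilon_m(t)\le\varepsilon\quad\Longrightarrow\quad\sum_{k=2m}^{3m}\|G_k\|_2^2\gtrsim E\gtrsim1.\tag{6.8}$$

**Step 3: averaging in $t$.** We claim that
$$\int_{1/4}^1\|G_k\|_2^2\,dt\lesssim m/\Lambda.\tag{6.9}$$
Put
$$\mathcal D_\Lambda(x)=\Big|\Lambda^{-1}\sum_{0\le l<\Lambda}e^{2\pi ilx}\Big|^2=\prod_{0\le l<r}\mathcal D_4(4^lx).$$
Then $|\hat G_k(s)|^2\le R_1(s)R_2(ts)\hat\varphi(4^{-4m}s)^2$, where
$$R_1(s)=\mathcal D_\Lambda(4^{-2m}s)\prod_{l\ge1}\cos^2(\pi4^{-l}s),\qquad R_2(s)=\mathcal D_\Lambda(4^{-k}s+\tfrac12)\prod_{l\ge1,\ l\ne k}\cos^2(\pi4^{-l}s).$$

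For $|s|\le4^{k-1}$ we have $\mathcal D_\Lambda(v_ks+\frac12)\le2\Lambda^{-2}$ and $\cos^2(\pi v_ks)\ge\frac12$. So $|\hat G_k|^2\le4\Lambda^{-2}|\hat f|^2$ there. By (2.5), these frequencies contribute $O(m\Lambda^{-2})$.

For higher frequencies we use the following fact. If $Q_1,\dots,Q_j$ are $1$-periodic trigonometric polynomials of degree at most $3$, then the mean of $\prod_{l\le j}Q_l(4^{-l}s)$ over its period $4^j$ is the product of their means. Indeed, $\sum c_l4^{-l}=0$ with integers $|c_l|\le3$ forces every $c_l=0$.

The polynomials $\cos^2(\pi x)$ and $\mathcal D_4(x)$ take values in $[0,1]$ and have means $1/2$ and $1/4$. Let $j\ge k$.

* In $R_1$, keep the factors $\mathcal D_4(4^{-l}s)$ for $2m-r<l\le2m$, and the cosines for the other $l\le j$.
* In $R_2$, keep the factors $\mathcal D_4(4^{-l}s)$ for $k-r<l<k$, and the cosines for the other $l\le j$ with $l\ne k$. The shift by $\frac12$ does not affect these factors.

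This gives $\int_{|s|\le4^j}(R_1+R_2)\lesssim2^{j-r}$. Changing variables from $(s,t)$ to $(s,ts)$, we see that the range $4^{j-1}<|s|\le4^j$ contributes at most
$$C\,4^{-j}(2^{j-r})^2\min(1,4^{4m-j})=C\Lambda^{-1}\min(1,4^{4m-j}).$$
Summing over $j\ge k$ proves (6.9).

By (6.8), (6.9) and Markov's inequality, the set in question has measure $O(m^2/\Lambda)=O(m^3\varepsilon)$. $\square$

## 7. Proof of Theorem B and of the upper bound in Theorem A

**The four-corner set.** Let $m\asymp\log N$ be as in §4. Apply Proposition 3, split dyadically according to the size of $\varepsilon_m$ between $m/N$ and $1$, and use Proposition 5 on each part. This gives
$$\int_{1/4}^1p_N\,dt\lesssim\frac mN+\int_{1/4}^1\min\Big(1,\frac m{N\varepsilon_m}\Big)dt\lesssim\frac{m^4\log N}{N}\lesssim\frac{(\log N)^5}N.$$

Write $S=\mathcal C\times\mathcal C$. The set $\mathcal C$ is a union of $2^k$ translates of $4^{-k}\mathcal C$. So $\pi_{4^{-k}t}S$ is a union of $2^k$ translates of $4^{-k}\pi_tS$, and $p_N(4^{-k}t)\lesssim2^{-k}p_{N-k}(t)$. Therefore
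$$\int_0^1p_N\,dt\lesssim2^{-N}+\sum_{k\le N/2}8^{-k}\int_{1/4}^1p_{N-k}\,dt\lesssim\frac{(\log N)^5}N.$$
The symmetries of the square give the remaining directions.

**Admissible sets.** Propositions 3 and 4, with $\varepsilon=N^{-1/2}$, give
$$\int_{-1}^1p_N\,dt\lesssim mN^{-1/2}+mN^{-\kappa/2}\lesssim N^{-c}.$$
In particular, $p_N\to0$ almost everywhere.

By Proposition 2, $\sum_nn\Gamma_{1,n}(t)<\infty$ for almost every $t$. For such $t$, (4.1) gives $E_n=\sigma(t)n+O_t(1)$ for some $\sigma(t)\ge0$. Since $p_nE_n\ge1$ and $p_n\to0$, we have $\sigma(t)>0$ almost everywhere. Hence $p_n\gtrsim_t1/n$ and $\varepsilon_m(t)\to3$. Proposition 3 and the Borel–Cantelli lemma now give $p_N\lesssim_t\log N/N$ for almost every $t$.

**Regular families.** We repeat the linearisation argument of [CDT, LMT]. Let $k=\lceil n/2\rceil$, and choose $x_w\in S_w$ for each $w\in D^k$. On $S_w(L^{-n})$,
$$\Phi_\alpha(x)=\Phi_\alpha(x_w)+\lambda(\alpha,x_w)P_{\theta(\alpha,x_w)}(x-x_w)+O(L^{-n}).$$
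A union of intervals of length at least $L^{-n}$ has measure comparable to that of its $CL^{-n}$-neighbourhood. So
$$|\Phi_\alpha(S_w(L^{-n}))|\lesssim L^{-k}\,|P_{\theta(\alpha,x_w)}(S(L^{k-n}))|.$$
Integrate in $\alpha$, using that $\theta(\cdot,x_w)$ is bi-Lipschitz, and sum over $w$. This gives
$$\operatorname{Fav}_\Phi(S(L^{-n}))\lesssim\operatorname{Fav}(S(L^{-\lfloor n/2\rfloor})).$$
Theorem B and the upper bound in Theorem A follow. $\square$

## 8. The lower bounds

**Proof of Theorem C.** Put
$$\omega(\alpha,x)=r^{-1}\mu\{x':|\Phi_\alpha(x)-\Phi_\alpha(x')|\le r\}.$$
Partition $\mathbb R$ into intervals of length $r$. The preimage of each interval meeting $\Phi_\alpha(F)$ contributes at most $r$ to $\int\omega^{-1}d\mu$. Also, $\Phi_\alpha(B(x,r))$ contains an interval of radius $cr$ about $\Phi_\alpha(x)$. Hence
$$|\Phi_\alpha(F(r))|\gtrsim\int\frac{d\mu(x)}{\omega(\alpha,x)}.$$
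The sets $Y_I=\{(\alpha,x):\theta(\alpha,x)\in I\}$, $I\in\mathcal I$, are disjoint, and $Y_I$ has $d\alpha\,d\mu$-measure $\asymp|I|$. By Cauchy–Schwarz,
$$\operatorname{Fav}_\Phi(F(r))\gtrsim\sum_{I\in\mathcal I}\frac{|I|^2}{\int_{Y_I}\omega}.$$

Write $\int_{Y_I}\omega$ as an integral over pairs $(x,x')$. By (1.1), the integrand is $O(\min(r^{-1},|x-x'|^{-1}))$. By Taylor's formula, it vanishes unless $|P_\theta(x-x')|\lesssim r+|x-x'|^2$ for some $\theta\in I$.

If $Cr/|I|\le|x-x'|\le|I|/C$ with $C$ large, this condition forces $P_{\theta'}(x-x')=0$ for some $\theta'\in3I$. These pairs contribute $O(J_r(3I))$. Every other pair has $|x-x'|\le r$ or lies in one of $O(\log(2/|I|))$ dyadic ranges of distances. Each of these classes contributes $O(1)$, by the growth condition on $\mu$. $\square$

**Proof of the improved lower bound in Theorem A.** We use the dyadic sectors of Bateman and Volberg [BaV]. By symmetry, we may assume that $\theta(\alpha,x)$ takes the value $\theta_0=\arctan\frac12$ at the given point. Replace $S$ by a small piece $S_w$ containing that point. Theorem C then applies with $\Theta=[\theta_0-c,\theta_0+c]$, the natural measure $\mu$, and $r=4^{-n}$.

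The digits $a+b/2$, $a,b\in\{0,1\}$, form an arithmetic progression of length four. So $P_{\theta_0\#}\mu$ is uniform on an interval, and the four first-level pieces project onto its four quarters.

Suppose that $x,x'$ lie in different first-level pieces and that $P_\theta(x-x')=0$ for some $|\theta-\theta_0|\le\delta$. Then both $P_{\theta_0}x$ and $P_{\theta_0}x'$ lie within $O(\delta)$ of one of the three division points. These pairs have $\mu\times\mu$-measure $O(\delta^2)$.

By self-similarity, the corresponding pairs with exactly $j$ common initial digits have measure $O(4^{-j}\delta^2)$, and their distance is $\asymp4^{-j}$. Summing over $j\le n+O(1)$ gives
$$J_r([\theta_0-\delta,\theta_0+\delta])\lesssim n\delta^2.$$

Take the intervals $I=[\theta_0+\delta,\theta_0+2\delta)$ for dyadic $\delta\in[n^{-1/4},c/2]$. There are $\asymp\log n$ of them, and each contributes $\gtrsim1/n$ in Theorem C. Hence $\operatorname{Fav}_\Phi(S(4^{-n}))\gtrsim\log n/n$. $\square$

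## References

* [BaV] M. Bateman, A. Volberg, *An estimate from below for the Buffon needle probability of the four-corner Cantor set*, Math. Res. Lett. 17 (2010).
* [BLV] M. Bond, I. Łaba, A. Volberg, *Buffon's needle estimates for rational product Cantor sets*, Amer. J. Math. 136 (2014).
* [BoV1] M. Bond, A. Volberg, *Circular Favard length of the four-corner Cantor set*, J. Geom. Anal. 21 (2011).
* [BoV2] M. Bond, A. Volberg, *Buffon's needle landing near Besicovitch irregular self-similar sets*, Indiana Univ. Math. J. 61 (2012).
* [BT] R. Bongers, K. Taylor, *Transversal families of nonlinear projections and generalizations of Favard length*, Anal. PDE 16 (2023); arXiv:2105.01708.
* [CDT] L. Cladek, B. Davey, K. Taylor, *Upper and lower bounds on the rate of decay of the Favard curve length for the four-corner Cantor set*, Indiana Univ. Math. J. 71 (2022).
* [CSS] A. Chang, P. Shmerkin, V. Suomala, *Sharp Favard length of random Cantor sets*, arXiv:2512.17753.
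* [JMMR] K. Jia, L. Mangiapanello, C. Marshall, V. Risner, *Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets*, arXiv:2610.22908.
* [Ke] R. Kenyon, *Projecting the one-dimensional Sierpinski gasket*, Israel J. Math. 97 (1997).
* [LMT] I. Łaba, A. McDonald, K. Taylor, *Favard length and generalized projections*, arXiv:2607.28793.
* [Mar] C. Marshall, *Improved power laws for the Favard length problem in all dimensions*, arXiv:2509.02882.
* [Mat] P. Mattila, *Orthogonal projections, Riesz capacities, and Minkowski content*, Indiana Univ. Math. J. 39 (1990).
* [MTV] J. Mateu, X. Tolsa, J. Verdera, *The planar Cantor sets of zero analytic capacity and the local T(b)-theorem*, J. Amer. Math. Soc. 16 (2003).
* [NPV] F. Nazarov, Y. Peres, A. Volberg, *The power law for the Buffon needle probability of the four-corner Cantor set*, Algebra i Analiz 22 (2010).
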